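\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\Dl}{\Delta}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\g}{\gamma}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\bb}{\hat\beta}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

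\begin{document}
\baselineskip = 14pt

\title[Upper tail of the two-dimensional KPZ equation]
{Upper tail and critical moment threshold for the two-dimensional KPZ equation in weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the KPZ equation on $\R^2$, with the noise mollified at scale $\eps$, throughout the weak disorder regime. We determine the logarithmic asymptotics of the upper tail, with the exact constant, at all heights $1\ll y\ll\eps^{-2}$. The tail is Gaussian for $y\ll|\log\eps|$. At heights of order $|\log\eps|$ it is governed by an explicit rate function, which becomes affine beyond a critical point. We also identify a sharp threshold of order $|\log\eps|$ for the moments of the stochastic heat equation, given by the optimal Gagliardo--Nirenberg constant. Moment asymptotics were previously available, for the lattice version of the model, up to order $|\log\eps|^{1/2}$.
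\end{abstract}

\maketitle

\section{The two-dimensional KPZ equation in weak disorder}\label{SEC:1}

This paper concerns the upper tail of the solution to the KPZ equation on $\R^2$, which formally reads
\[
\partial_t h=\tfrac12\Dl h+\tfrac12|\nb h|^2+\sqrt\ld\,\xi,\qquad h(0,\cdot)=0,
\]
where $\xi$ is a space-time white noise. The equation is scaling critical, and the coupling constant $\ld>0$ has to vanish logarithmically as the regularization is removed; see \eqref{ld}.

We begin with the definition of the model. Fix an even function $0\le\varphi\in C_c^\infty(\R^2)$ with $\int\varphi=1$, and put $V=\varphi*\varphi$. Fix $0<\bb<1$. Given small $\eps>0$, set
\begin{align}\label{ld}
T=\eps^{-2},\qquad L=\log T,\qquad \ld=\frac{4\pi\bb^2}{L}.
\end{align}
Let $\xi_\eps$ be the spatial convolution of $\xi$ with $\eps^{-2}\varphi(\cdot/\eps)$, and let $u_\eps$ be the It\^o solution of
\[
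\partial_tu_\eps=\tfrac12\Dl u_\eps+\sqrt\ld\,u_\eps\xi_\eps,\qquad u_\eps(0,\cdot)=1.
\]
Then $h_\eps=\log u_\eps$ solves the mollified KPZ equation with the usual counterterm. By scaling and the Feynman--Kac formula, $u_\eps(1,0)$ has the law of the polymer partition function
\begin{align}\label{Z}
Z=\EE\bigg[\exp\bigg(\sqrt\ld\int_0^T\!\!\int_{\R^2}\varphi(x-B_t)\,\xi(dt,dx)-\frac12\ld V(0)T\bigg)\bigg],
\end{align}
where $B$ is a planar Brownian motion started at $0$. We write $\EE$ for averages over paths and $\PP,\E$ for the noise. Unless stated otherwise, limits are taken as $T\to\infty$.

The condition $\bb<1$ defines the weak disorder regime. Caravenna, Sun, and Zygouras \cite{CSZ1} proved that $h_\eps(1,0)$ then converges in law to a Gaussian variable with mean $-\s^2/2$ and variance
\[
\s^2=\log\frac1{1-\bb^2}.
\]
The rescaled fluctuations of $h_\eps$ converge to a log-correlated Gaussian field; see \cite{CD,CSZ2,Gu}. It is natural to ask how far into the tail the Gaussian law persists, and what replaces it. In one dimension the upper tail is well understood \cite{CG,DT,LT}. In two dimensions the question has been studied through the moments of the lattice analogue of $Z$. Lygkonis and Zygouras \cite{LZ} treated moments of fixed order $n$. Cosco and Zeitouni \cite{CZ1,CZ2} and Cosco and Nakajima \cite{CN} obtained the log-normal asymptotics for $n=O(\sqrt L)$; see also \cite{LX} for the lower bound. These asymptotics fail when $n$ is a large multiple of $L$ \cite{CZ2}. To our knowledge, the behavior for $n\gg\sqrt L$, the location of the transition, and the large deviation rate function have remained open, on the lattice as well as in the continuum. We settle these questions for the KPZ equation.

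Let $Q$ be the positive radial solution in $H^1(\R^2)$ of $-\Dl Q+Q=Q^3$. By \cite{Wein},
\begin{align}\label{GN}
a_*\|u\|_{L^4}^4\le\|\nb u\|_{L^2}^2\|u\|_{L^2}^2,\qquad a_*=\tfrac12\|Q\|_{L^2}^2,
\end{align}
with equality for $u=Q$. For $0\le a\le a_*$, define
\begin{align}\label{F}
F(a)=\frac12+\sup_{\|u\|_{L^2}=1}\int_{\R^2}\Big(\frac a2|u|^4-\frac12|\nb u|^2-\frac18|x|^2|u|^2\Big)dx.
\end{align}
We then set
\begin{align}\label{Ld}
\kk_c=\frac{a_*}{4\pi}\cdot\frac{1-\bb^2}{\bb^2},\qquad
\Ld(\kk)=\kk\int_0^1F\bigg(\frac{4\pi\bb^2\kk}{1-\bb^2s}\bigg)ds\quad(0\le\kk\le\kk_c),
\end{align}
and
\[
I(x)=\sup_{0\le\kk\le\kk_c}\big(\kk x-\Ld(\kk)\big)\quad(x\ge0),\qquad x_c=\Ld'(\kk_c).
\]
By Lemma \ref{LEM:F}, $x_c$ is finite, $I$ is strictly convex on $[0,x_c]$, and $I(x)=\kk_cx-\Ld(\kk_c)$ for $x\ge x_c$. None of these quantities depends on $\varphi$.

\begin{theorem}\label{THM:1}
Let $0<\bb<1$, and let $y=y(T)$ satisfy $y\to\infty$ and $y/T\to0$. Then
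\begin{align}\label{tail}
-\log\PP\big(h_\eps(1,0)\ge y\big)=(1+o(1))\Big\{L^2I\Big(\frac yL\Big)+\frac{a_*}{4\pi}\,y\log y\Big\}.
\end{align}
Namely, the left-hand side is asymptotic to
\begin{itemize}
\item[(a)] $y^2/(2\s^2)$, if $y/L\to0$\textup{;}
\item[(b)] $L^2I(x)$, if $y/L\to x\in(0,\infty)$\textup{;}
\item[(c)] $y\big(\kk_cL+\frac{a_*}{4\pi}\log y\big)$, if $y/L\to\infty$.
\end{itemize}
\end{theorem}

The change in the behavior of $I$ at $x_c$ corresponds to the following phase transition for the moments.

\begin{theorem}\label{THM:2}
Let $0<\bb<1$, and let $n=n(T)$ be integers tending to $\infty$.

\smallskip\noindent
\textup{(i) (weak coupling regime).} If $\limsup n/L<\kk_c$, then
\[
\log\E[Z^n]=(1+o(1))\,L^2\Ld(n/L).
\]
In particular, $\log\E[Z^n]=(1+o(1))\,\s^2n^2/2$ whenever $n=o(L)$.

\smallskip\noindent
\textup{(ii) (strong coupling regime).} If $n/L\to\kk\in(\kk_c,\infty)$, then
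\[
\log\E[Z^n]=T^{\al_*+o(1)},\qquad \al_*=\min\Big(1,\frac{4\pi}{a_*}(\kk-\kk_c)\Big).
\]
\end{theorem}

Since $\Ld(\kk)>\s^2\kk^2/2$ for $\kk>0$, the range $n=o(L)$ for the log-normal asymptotics is optimal.

Our starting point is the work of Greco, Oh, Tao, and Tolomeo \cite{GOTT} on log-correlated Gibbs measures with a focusing quartic interaction of strength $\ld_N$, frequency cutoff $N$, and $L^2$-cutoff $K_N$. They found a transition when $\ld_N(K_N+\log N)$ is of order one. The threshold $n=\kk_cL$ above can be written as
\[
\ld\Big(\frac n{a_*}+\frac{\log T}{4\pi}\Big)=1,
\]
so that the number of replicas takes the place of $K_N$. We use two ideas from \cite{GOTT}. In the upper bound, the frequencies are split at a level determined by the energy of the competitor in a variational problem. In the lower bound, we use a drift with two parts, one acting on the logarithmically many small scales and the other producing a deterministic profile; drifts of this kind go back to \cite{TW,OST}. Two further steps are needed here. To get exact constants, we charge the logarithm and the Gagliardo--Nirenberg term to disjoint parts of the energy. To reach the heights $y\ge x_cL$, where the moments of $Z$ give no sharp lower bound on the tail, we compare $Z$ with a family of confined polymers.

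We mention some related works. The functional in \eqref{F} is studied in \cite{GS}. It was derived from attractive Bose gases in \cite{LNR,NR,JV}, for interaction ranges that are not exponentially small in the particle number. We need exponentially small and even smaller ranges. The combination of $Q$ with a scale-dependent coupling constant is due to Hammer and Son \cite{HS}. They predicted that the binding energy of $n$ planar bosons with point interactions grows like $e^{4\pi n/a_*}$, and Frank and Seiringer \cite{FS} recently proved this exponential rate. Its reciprocal is the coefficient of $y\log y$ in \eqref{tail}. For bounds on the moments and the tail at the critical point $\bb=1$, see \cite{GN,LW}. Our proofs do not use these results.

\begin{remark}\rm
(i) Since $p^{-1}\log\E[Z^p]$ is non-decreasing in $p$, Theorem \ref{THM:2} extends to real exponents.

\smallskip\noindent
(ii) We do not treat the moments when $n/L\to\kk_c$, heights $y\ges T$, or lattice polymers. Our argument uses Brownian scaling and the bound $0\le\widehat V\le1$.
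\end{remark}

\section{Preliminary lemmas}

Implicit constants may depend on $\varphi$ and $\bb$. We write $V_\ell(x)=\ell^2V(\ell x)$ and $\widehat V(q)=\int V(x)e^{-iq\cdot x}dx$. Note that $0\le V\le V(0)$, $\int V_\ell=1$, and $0\le\widehat V\le1$.

\subsection{Deterministic estimates}

Let $A$ denote either of the operators
\begin{align}\label{A}
-\tfrac12\Dl+\tfrac18|x|^2\quad\text{(harmonic case)},\qquad -\tfrac12\Dl+\tfrac12\quad\text{(flat case)}
\end{align}
on $L^2(\R^2)$. In both cases, $A\ge\frac12$, $A\ge-\frac12\Dl$, and $\|\Dl f\|_{L^2}\les\|Af\|_{L^2}$. In the harmonic case, $\frac12$ is a simple isolated eigenvalue, with eigenfunction $u_0=(2\pi)^{-1/2}e^{-|x|^2/4}$. Put $F_A=F$ in the harmonic case and $F_A=0$ in the flat case. By \eqref{F} and \eqref{GN},
\begin{align}\label{FA}
\frac a2\|u\|_{L^4}^4\le\jb{u,(A-\tfrac12)u}+F_A(a)\qquad\text{for }\|u\|_{L^2}=1,\ 0\le a\le a_*.
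\end{align}

\begin{lemma}\label{LEM:F}
\textup{(i)} The function $F$ is convex, non-decreasing, and continuous on $[0,a_*]$, with $F(0)=0$ and $F(a_*)=\frac12$. Moreover, $F(a)/a>\frac1{8\pi}$ for $a>0$, and $F(a)/a\to\frac1{8\pi}$ as $a\to0$.

\smallskip\noindent
\textup{(ii)} The function $\Ld$ is convex and $C^1$ on $[0,\kk_c]$. We have $\Ld(\kk)>\s^2\kk^2/2$ for $\kk>0$, and $\Ld(\kk)/\kk^2\to\s^2/2$ as $\kk\to0$.

\smallskip\noindent
\textup{(iii)} The function $I$ is strictly convex on $[0,x_c]$ and equals $\kk_cx-\Ld(\kk_c)$ on $[x_c,\infty)$. We have $I(x)/x^2\to1/(2\s^2)$ as $x\to0$.
\end{lemma}

\begin{proof}
By \eqref{GN}, $F\le\frac12$. Testing with $mQ(m\,\cdot)/\|Q\|_{L^2}$ and letting $m\to\infty$ gives $F(a_*)=\frac12$. Being a finite supremum of non-decreasing affine functions on a closed interval, $F$ is convex, non-decreasing, and continuous.

We have $\|u_0\|_{L^4}^4=\frac1{4\pi}$, and $u_0$ does not solve the Euler--Lagrange equation when $a>0$. Thus $F(a)>\frac a{8\pi}$. In \eqref{F}, we may therefore restrict to those $u$ for which $d=\jb{u,(A-\frac12)u}\le\frac a2\|u\|_{L^4}^4$. Then \eqref{GN} gives $d\le\frac a{a_*}(d+\frac12)$, so that $d=O(a)$ as $a\to0$. By the spectral gap, $u$ is within $O(\sqrt a)$ of $u_0$ in $H^1$, up to a phase. Hence $F(a)\le\frac a{8\pi}+O(a^{3/2})$, which proves (i).

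For $c>0$, the function $\kk F(c\kk)$ is convex, and hence so is $\Ld$. A change of variables gives
\[
\Ld(\kk)=4\pi\kk^2\int_{4\pi\bb^2\kk}^{4\pi\bb^2\kk/(1-\bb^2)}\frac{F(a)}{a^2}\,da,
\]
and (ii) follows from (i). Part (iii) follows from (ii) by Legendre duality.
\end{proof}

In particular, $F(a)/a$ extends to a positive continuous function on $[0,a_*]$. Therefore,
\begin{align}\label{Fcont}
F(a')/F(a)\to1\quad\text{as }a'/a\to1,\quad\text{uniformly for }a,a'\in(0,a_*].
\end{align}

On $L^2(\R^{2n})$, a subscript $i$ indicates that a one-body operator acts on the variable $x_i$. We use the seminorms
\[
\|f\|_{ij}^2=\int_{\R^{2n}}V_\ell(x_i-x_j)|f|^2dx,\qquad i\ne j.
\]

\begin{lemma}\label{LEM:two}
Uniformly in $\ell>0$ and $z>0$, we have
\begin{align}
\|f\|_{ij}^2&\le\Big(\frac{\log_+\ell}{2\pi}+C\Big)\jb{f,(A_i+A_j+1)f},\label{two1}\\
\|f\|_{ij}^2&\les z^{-\frac12}\jb{f,(A_i+z)^{\frac34}(A_j+z)^{\frac34}f}.\label{two2}
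\end{align}
\end{lemma}

\begin{proof}
We may assume that $n=2$. In terms of $r=x_1-x_2$, we have $A_1+A_2+1\ge1-\Dl_r$. The kernel of $(1-\Dl)^{-1}$ is positive, so Schur's test with the weight $V_\ell^{1/2}$ gives
\[
\big\|V_\ell^{\frac12}(1-\Dl)^{-1}V_\ell^{\frac12}\big\|\le\|(1-\Dl)^{-1}V_\ell\|_{L^\infty}\le\frac1{4\pi^2}\int\frac{\widehat V(q/\ell)}{1+|q|^2}dq\le\frac{\log_+\ell}{2\pi}+C.
\]
This proves \eqref{two1}.

Let $m(p)=(\frac12|p|^2+z)^{3/4}$. For every $p$, we have $\int m(k)^{-1}m(p-k)^{-1}dk\le\int m^{-2}\les z^{-1/2}$. By Plancherel's identity and the Cauchy--Schwarz inequality,
\[
\int|f(x+r,x)|^2dx\les\int\Big(\int|\widehat f(k,p-k)|\,dk\Big)^2dp\les z^{-\frac12}\iint m(p_1)m(p_2)|\widehat f|^2dp_1dp_2,
\]
uniformly in $r$. We integrate against $V_\ell(r)dr$. Since $t\mapsto t^{3/4}$ is operator monotone, $(-\frac12\Dl+z)^{3/4}\le(A+z)^{3/4}$, and \eqref{two2} follows.
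\end{proof}

The next lemma handles particles of bounded energy. Its proof is a form of an argument of L\'evy-Leblond \cite{LL}; see also \cite{LY}.

\begin{lemma}\label{LEM:MF}
Let $K>0$, $P=\ind_{\{A\le K\}}$, and $0<a\le a_*$. For every $\Phi\in L^2(\R^{2n})$ that is symmetric in $x_1,\dots,x_n$, we have
\[
\sum_{i<j}\|P_iP_j\Phi\|_{ij}^2\le\frac na\Big\langle\Phi,\Big(\sum_i(A_i-\tfrac12)P_i+nF_A(a)\Big)\Phi\Big\rangle+Cn^{\frac32}K\|\Phi\|_{L^2}^2,
\]
where $C$ is independent of $n,\ell,K$, and $a$.
\end{lemma}

\begin{proof}
The operators on both sides commute with every $P_i$. We may thus replace $\Phi$ by $\prod_{i\in J}P_i\prod_{i\notin J}(1-P_i)\Phi$ for a set $J$ of $k\le n$ indices, and freeze the variables outside $J$. The cases $k\le1$ are trivial. It remains to show that
\begin{align}\label{MF1}
\binom k2\|\Phi\|_{12}^2\le\frac{k^2}a\Big(\jb{\Phi,(A_1-\tfrac12)\Phi}+F_A(a)\Big)+Cn^{\frac32}K
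\end{align}
for $2\le k\le n$ and a normalized symmetric $\Phi$ in the range of $P^{\otimes k}$.

Let $R=\sqrt nK$, and define $w$ by $\widehat w(q)=\widehat V(q/\ell)\ind_{\{|q|^2\le R\}}$. Then $|w|\le w(0)\les R$. Since $e^{iq\cdot x}$ shifts frequencies by $q$,
\[
\|Pe^{iq\cdot x}P\|\le2\big\|\ind_{\{|\nb|\ge|q|/2\}}P\big\|\les K|q|^{-2}.
\]
Let $(x_1,\dots,x_k)$ have the law $|\Phi|^2dx$, and put $\bar w=\EE[w(x_1-x_2)]$. By Fourier inversion,
\begin{align}\label{MF2}
\big|\|\Phi\|_{12}^2-\bar w\big|\les\int_{|q|^2>R}K^2|q|^{-4}dq\les K^2/R.
\end{align}

Let $u$ be the $L^2$-normalization of $\Phi(\cdot,x_2,\dots,x_k)$. Then $\rho=|u|^2$ is the conditional density of $x_1$ given the other variables. Put $\nu=\frac1{k-1}\sum_{j\ge2}\dl_{x_j}$ and $D(\rho,\nu)=\iint w(x-x')\rho(dx)\nu(dx')$. By symmetry,
\[
\EE[D(\rho,\nu)]=\bar w,\qquad\EE[D(\nu,\nu)]\le\bar w+\frac{2w(0)}{k-1}.
\]
As $0\le\widehat w\le1$, we have $2D(\rho,\nu)\le D(\rho,\rho)+D(\nu,\nu)$ and $D(\rho,\rho)\le\|u\|_{L^4}^4$. Together with \eqref{FA}, this gives
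\[
\bar w\le\EE\big[\|u\|_{L^4}^4\big]+\frac{2w(0)}{k-1}\le\frac2a\Big(\jb{\Phi,(A_1-\tfrac12)\Phi}+F_A(a)\Big)+\frac{CR}{k-1}.
\]
Combining this with \eqref{MF2}, we obtain \eqref{MF1}, since $nR+n^2K^2/R=2n^{3/2}K$.
\end{proof}

\subsection{Tools from probability}

Given $\om\ge0$, let $X$ solve $dX_t=-\om X_tdt+dB_t$ with $X_0=0$. Let $Z_\om$ be defined by \eqref{Z} with $X$ in place of $B$, so that $Z_0=Z$. We set
\[
S=2\om T.
\]
By Girsanov's theorem, the law of $X$ on $[0,T]$ has the density
\[
\exp\Big(\om T-\frac\om2|B_T|^2-\frac{\om^2}2\int_0^T|B_t|^2dt\Big)\le e^{S/2}
\]
with respect to the Wiener measure. Hence, almost surely,
\begin{align}\label{comp}
\log Z\ge\log Z_\om-S/2.
\end{align}

We now pass to self-similar variables. This is a version of the correspondence between scaling dimensions and energies in a harmonic trap; see \cite{NS}. Let $\g$ be the standard Gaussian measure on $\R^{2n}$. Let $Y=(Y^1,\dots,Y^n)$ be the stationary Ornstein--Uhlenbeck process with generator $\frac12\Dl-\frac12x\cdot\nb$ and invariant measure $\g$. Define
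\[
\tau(t)=\log\frac{e^{2\om t}-1}{2\om},\qquad\ell(\tau)=(e^{-\tau}+2\om)^{-\frac12},\qquad\tau_T=\tau(T),
\]
with $\tau(t)=\log t$ if $\om=0$. Then $dt=\ell(\tau)^2d\tau$. A comparison of covariances shows that the processes $\ell(\tau(t))Y^i_{\tau(t)}$ are independent copies of $X$. Integrating out the noise, we obtain
\begin{align}\label{mom}
\E[Z_\om^n]=\EE\bigg[\exp\int_{-\infty}^{\tau_T}W_{\ell(\tau)}(Y_\tau)d\tau\bigg],\qquad W_\ell(x)=\ld\sum_{i<j}V_\ell(x_i-x_j).
\end{align}
Since $\ell(\tau)^2\le e^\tau$, the negative times contribute little:
\begin{align}\label{neg}
0\le\int_{-\infty}^0W_{\ell(\tau)}(Y_\tau)d\tau\le\ld n^2V(0).
\end{align}

We also need a local form of the G\"artner--Ellis lower bound, involving only integer moments.

\begin{lemma}\label{LEM:GE}
Let $\Xi=\Xi(T)$ be real random variables, and let $p=p(T)$ and $m=m(T)$ tend to $\infty$. Suppose that
\[
(pm)^{-1}\log\E\big[e^{\lfloor tp\rfloor\Xi}\big]\to\Gamma(t)\in\R
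\]
for all $t$ near $t_0>0$, and that $\Gamma$ is differentiable at $t_0$. If $\limsup y/m<\Gamma'(t_0)$, then
\[
\limsup\frac{-\log\PP(\Xi\ge y)}{pm}\le t_0\Gamma'(t_0)-\Gamma(t_0).
\]
\end{lemma}

\begin{proof}
Let $\widetilde\PP$ be the probability measure proportional to $e^{\lfloor t_0p\rfloor\Xi}d\PP$, and let $\Omega_\dl=\{|\Xi/m-\Gamma'(t_0)|<\dl\}$. For small $t>0$, Markov's inequality bounds $\widetilde\PP(\Omega_\dl^c)$ by
\[
\sum_\pm\exp\Big(pm\big\{\Gamma(t_0\pm t)-\Gamma(t_0)\mp t\Gamma'(t_0)-t\dl+o(1)\big\}\Big),
\]
which tends to $0$. Hence $\PP(\Omega_\dl)\ge\exp\big(pm\{\Gamma(t_0)-t_0(\Gamma'(t_0)+\dl)+o(1)\}\big)$. For small $\dl$ and large $T$, we have $\Omega_\dl\subset\{\Xi\ge y\}$. Now let $\dl\to0$.
\end{proof}

\subsection{Variational formulation}

For a real-valued $\psi\in H^1(\g)$, define
\[
\mathcal W_\ell(\psi)=\int_{\R^{2n}}\Big(W_\ell\psi^2-\frac12|\nb\psi|^2\Big)d\g.
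\]
With $\Psi=\psi\,u_0^{\otimes n}$ and the harmonic operator $A$, an integration by parts gives
\begin{align}\label{GST}
\|\psi\|_{L^2(\g)}=\|\Psi\|_{L^2},\qquad\mathcal W_\ell(\psi)=\Big\langle\Psi,\Big(W_\ell-\sum_i(A_i-\tfrac12)\Big)\Psi\Big\rangle.
\end{align}
We call $\psi$ \emph{admissible} if it is smooth, bounded together with all its derivatives, bounded below by a positive constant, and normalized in $L^2(\g)$. Part (ii) of the next lemma is the lower bound in the Bou\'e--Dupuis formula \cite{BD}, evaluated on stationary drifts as in the theory of Donsker and Varadhan \cite{DV}.

\begin{lemma}\label{LEM:var}
Let $\mathcal M=\log\EE\big[\exp\int_0^{\tau_T}W_{\ell(\tau)}(Y_\tau)d\tau\big]$.

\smallskip\noindent
\textup{(i)} Let $\Theta$ be continuous. If $\mathcal W_{\ell(\tau)}(\psi)\le\Theta(\tau)\|\psi\|_{L^2(\g)}^2$ for all symmetric $\psi$ and $0\le\tau\le\tau_T$, then $\mathcal M\le\int_0^{\tau_T}\Theta(\tau)d\tau$.

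\smallskip\noindent
\textup{(ii)} Let $J_k\subset[0,\tau_T]$ be finitely many closed intervals at mutual distance at least $1$, and let $\psi_k$ be admissible. Then, with an absolute constant $C$,
\[
\mathcal M\ge\sum_k\bigg\{\int_{J_k}\mathcal W_{\ell(\tau)}(\psi_k)d\tau-\int\big(\log\psi_k^2+C|x|^2\big)\psi_k^2\,d\g\bigg\}.
\]
\end{lemma}

\begin{proof}
(i) The function $\psi_\tau(x)=\EE\big[\exp\int_\tau^{\tau_T}W_{\ell(\tau')}(Y_{\tau'})d\tau'\,\big|\,Y_\tau=x\big]$ is symmetric. By the backward Feynman--Kac equation,
\[
-\tfrac d{d\tau}\|\psi_\tau\|_{L^2(\g)}^2=2\mathcal W_{\ell(\tau)}(\psi_\tau).
\]
Since $\psi_{\tau_T}=1$ and $e^{\mathcal M}\le\|\psi_0\|_{L^2(\g)}$, the claim follows from Gr\"onwall's inequality.

(ii) Let $\mathsf P$ be the law of $Y$ restricted to $\bigcup_kJ_k$. Let $\mathsf R$ be the law under which the restrictions to the $J_k$ are independent stationary solutions of
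\[
dY_\tau=\big(-\tfrac12Y_\tau+\nb\log\psi_k(Y_\tau)\big)d\tau+dB_\tau.
\]
Their marginals are $\psi_k^2\g$. As $W_\ell\ge0$, Jensen's inequality gives
\[
\mathcal M\ge\sum_k\int_{J_k}\int W_{\ell(\tau)}\psi_k^2\,d\g\,d\tau-\EE_{\mathsf R}\Big[\log\frac{d\mathsf R}{d\mathsf P}\Big].
\]
By Girsanov's theorem and the Markov property, the relative entropy on the right equals
\[
\sum_k\int\Big(\frac{|J_k|}2|\nb\psi_k|^2+\psi_k^2\log\psi_k^2\Big)d\g-\sum_{(\tau,\tau')}\EE_{\mathsf R}\big[\log\mathsf k_{\tau'-\tau}(Y_\tau,Y_{\tau'})\big].
\]
Here $(\tau,\tau')$ runs over the gaps between consecutive intervals, and $\mathsf k_t$ is the transition density of $Y$ with respect to $\g$. With $r=e^{-t/2}$, Mehler's formula gives
\[
-\log\mathsf k_t(x,x')=n\log(1-r^2)+\frac{r^2|x|^2-2r\,x\cdot x'+r^2|x'|^2}{2(1-r^2)}\le C\big(|x|^2+|x'|^2\big)
\]
for $t\ge1$. This proves (ii).
\end{proof}

\section{Weak coupling regime: moment asymptotics}\label{SEC:weak}

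In this section we prove Theorem \ref{THM:2}\,(i). For use in Section \ref{SEC:strong}, we include the confined polymers. For $\al,s\in[0,1]$, put
\[
\kk_\al=\kk_c+\frac{a_*}{4\pi}\al,\qquad a(s)=\frac{n\ld}{1-\bb^2s}.
\]
The number $a(s)$ is the effective coupling of $n$ replicas at the length scale $T^{s/2}$. Note that
\begin{align}\label{aend}
a(1-\al)=\frac{a_*}{\kk_\al}\cdot\frac nL.
\end{align}

\begin{proposition}\label{PROP:mom}
Suppose that either $S=0$ or $L\les S=o(T)$, and that $L^{-1}\log(1+S)\to\al$. If $n\to\infty$ and $\limsup n/L<\kk_\al$, then
\begin{align}\label{mom1}
\log\E[Z_\om^n]=(1+o(1))\,n\bigg\{L\int_0^{1-\al}F(a(s))ds+S\,F(a(1-\al))\bigg\}.
\end{align}
\end{proposition}

Theorem \ref{THM:2}\,(i) is the case $S=0$. The upper bound in \eqref{mom1} rests on the following inequality, in which $\log\ell$ and $n$ play the roles of $\log N$ and $K_N$ in \cite{GOTT}.

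\begin{proposition}\label{PROP:key}
Let $A$ be either operator in \eqref{A}. There exist $C$ and $n_0$ such that, with $\eta_n=Cn^{-1/20}$, we have
\begin{align}\label{key}
\sum_{i<j}V_\ell(x_i-x_j)\le(1+\eta_n)\Big(\frac{\log_+\ell}{2\pi}+\frac na\Big)\Big(\sum_i(A_i-\tfrac12)+nF_A(a)+\eta_nan\Big)
\end{align}
as quadratic forms on symmetric functions, for all $n\ge n_0$, $\ell>0$, and $0<a\le a_*$.
\end{proposition}

Summing \eqref{two1} over all pairs would produce the product $n\log\ell$ in place of a sum. A fixed frequency cutoff does not help, since the particles may concentrate at any scale between $\ell^{-1}$ and $1$. We therefore let the cutoff depend on the energy, as in the proof of \cite[Proposition 3.1]{GOTT}. For the pair $(i,j)$ we use the energy of the \emph{other} particles, which commutes with $V_\ell(x_i-x_j)$. The logarithm is then paid only by the two most energetic particles.

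\begin{proof}[Proof of Proposition \ref{PROP:key}]
The operators $A_1,\dots,A_n$ commute. In their joint spectral representation, we treat them as real variables in $[\frac12,\infty)$. Set
\[
H=\sum_iA_i,\qquad\mu=\frac Hn,\qquad\mu_{ij}=\frac{H-A_i-A_j}n,\qquad M=n^{\frac25},
\]
and split $H-\frac n2=H_{\rm lo}+H_{\rm hi}$, where
\[
H_{\rm lo}=\sum_i(A_i-\tfrac12)\ind_{\{A_i\le M\mu\}},\qquad H_{\rm hi}=\sum_i(A_i-\tfrac12)\ind_{\{A_i>M\mu\}}.
\]
Order the indices by decreasing $A_i$, breaking ties by the index. Let $\Pi_{ij}$ be the indicator that $i,j$ are the first two indices in this order and that $\max(A_i,A_j)\ge H/4$. Then $\sum_{i<j}\Pi_{ij}\le1$.

Fix a normalized symmetric $\Psi$ in the form domain of $H$, and write $\jb G=\jb{\Psi,G\Psi}$.

\smallskip\noindent
$\bullet$ {\bf Step 1: the most energetic pair.}
Since $M\mu\ge\frac12$, we have $A_i+A_j+1\le H_{\rm hi}+4M\mu$. Where $\Pi_{ij}=1$, we also have $\mu\le4(A_i+A_j)/n$, and therefore
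\[
(1-16M/n)(A_i+A_j+1)\le H_{\rm hi}.
\]
By \eqref{two1} and $\sum\Pi_{ij}\le1$,
\begin{align}\label{K1}
\sum_{i<j}\|\Pi_{ij}\Psi\|_{ij}^2\le c_\ell\jb{H_{\rm hi}},\qquad c_\ell=(1+Cn^{-\frac35})\Big(\frac{\log_+\ell}{2\pi}+C\Big).
\end{align}

\smallskip\noindent
$\bullet$ {\bf Step 2: the energy-dependent cutoff.}
For $z>0$, let $f_z=\ind_{[z,ez)}$ and $P_i^z=\ind_{\{A_i\le Mz\}}$. We have $\int_0^\infty f_z(t)\frac{dz}z=1$ for all $t>0$. Since $\mu_{ij}$ commutes with $V_\ell(x_i-x_j)$,
\begin{align}\label{K2}
\|(1-\Pi_{ij})\Psi\|_{ij}^2=\int_0^\infty\|f_z(\mu_{ij})(1-\Pi_{ij})\Psi\|_{ij}^2\frac{dz}z.
\end{align}
Where $P_i^zP_j^zf_z(\mu_{ij})=1$, we have $A_i,A_j\le M\mu<H/4$, so that $\Pi_{ij}=0$. Hence $f_z(\mu_{ij})(1-\Pi_{ij})=G^{1,z}_{ij}+G^{2,z}_{ij}+G^{3,z}_{ij}$, where
\begin{align*}
G^{1,z}_{ij}&=P_i^zP_j^zf_z(\mu),\\
G^{2,z}_{ij}&=P_i^zP_j^z\big(f_z(\mu_{ij})-f_z(\mu)\big),\\
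G^{3,z}_{ij}&=(1-P_i^zP_j^z)f_z(\mu_{ij})(1-\Pi_{ij}).
\end{align*}
We estimate $\Sigma_k=\sum_{i<j}\int_0^\infty\|G^{k,z}_{ij}\Psi\|_{ij}^2\frac{dz}z$ for $k=1,2,3$.

The function $f_z(\mu)\Psi$ is symmetric, and $z\le\mu$ on its spectral support. Lemma \ref{LEM:MF} with $K=Mz$ yields
\begin{align}\label{K3}
\Sigma_1\le\frac na\big(\jb{H_{\rm lo}}+nF_A(a)\big)+Cn^{\frac32}M\jb\mu
=\frac na\big(\jb{H_{\rm lo}}+nF_A(a)\big)+Cn^{\frac9{10}}\jb H.
\end{align}

By \eqref{two2} with $Mz$ in place of $z$, we have $\|G^{2,z}_{ij}\Psi\|_{ij}^2\les Mz\|G^{2,z}_{ij}\Psi\|_{L^2}^2$. Where $G^{2,z}_{ij}\ne0$, one of the numbers $z,ez$ lies in $(\mu_{ij},\mu]$, while $\mu-\mu_{ij}\le2Mz/n$. For a given $\mu$, this confines $z$ to a subset of $(0,\mu]$ of $\frac{dz}z$-measure $O(M/n)$. Thus
\begin{align}\label{K4}
\Sigma_2\les n^2\cdot M\jb\mu\cdot\frac Mn=n^{\frac45}\jb H.
\end{align}

Where $G^{3,z}_{ij}\neq0$, we have $\max(A_i,A_j)>Mz$ and $z\le\mu_{ij}<ez$. Consequently,
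\[
z^{-\frac12}(A_i+z)^{\frac34}(A_j+z)^{\frac34}\le M^{-\frac14}\frac{(A_i+z)(A_j+z)}z\les M^{-\frac14}\Big(\frac{A_iA_j}{\mu_{ij}}+A_i+A_j+\mu\Big).
\]
Using \eqref{two2}, integrating in $z$, and summing over the pairs, we get
\[
\Sigma_3\les M^{-\frac14}n\bigg\langle H+\sum_{i<j}(1-\Pi_{ij})\frac{A_iA_j}{H-A_i-A_j}\bigg\rangle.
\]
We claim that the last sum is at most $4H$ pointwise. Relabel the variables so that $A_1\ge A_2\ge\cdots$.
\begin{itemize}
\item If $2\le i<j$, then $H-A_i-A_j\ge H/3$. These pairs contribute at most $3H/2$.
\item If $i=1$ and $j\ge3$, then $H-A_1-A_j\ge(H-A_1)/2$. These pairs contribute at most $2A_1\le2H$.
\item The pair $(1,2)$ is present only if $A_1<H/4$, and it then contributes at most $H/8$.
\end{itemize}
This proves the claim, and hence
\begin{align}\label{K5}
\Sigma_3\les n^{\frac9{10}}\jb H.
\end{align}

\smallskip\noindent
$\bullet$ {\bf Step 3: conclusion.}
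By Minkowski's inequality and \eqref{K1}--\eqref{K5},
\[
\Big(\sum_{i<j}\|\Psi\|_{ij}^2\Big)^{\frac12}\le\big(c_\ell\jb{H_{\rm hi}}\big)^{\frac12}+\Big(\frac na\big(\jb{H_{\rm lo}}+nF_A(a)\big)\Big)^{\frac12}+\Big(Cn^{-\frac1{20}}\frac na\cdot an^{-\frac1{20}}\jb H\Big)^{\frac12}.
\]
The Cauchy--Schwarz inequality in $\R^3$ then gives
\[
\sum_{i<j}\|\Psi\|_{ij}^2\le\Big(c_\ell+(1+Cn^{-\frac1{20}})\frac na\Big)\Big(\jb{H-\tfrac n2}+nF_A(a)+an^{-\frac1{20}}\jb H\Big).
\]
Finally, $a\jb H\le a_*\jb{H-\frac n2}+an$, and the additive constant in $c_\ell$ is $O(n^{-1})\cdot n/a$. This proves \eqref{key}.
\end{proof}

For the lower bound, we need functions which almost saturate \eqref{key}. We take a product profile times a logarithmic pair correction, so that the drift $\nb\log\psi$ is a sum of two parts. The pair correction is familiar from the dilute Bose gas \cite{LYng}. Here we can afford to support it on such short distances that different pairs hardly interfere.

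\begin{lemma}\label{LEM:trial}
Let $s\in[0,1]$ and $0<\dl<1$. Suppose that $n\to\infty$, that $a(s)\to a_\infty\in[0,a_*)$, and that $\ell_0\to\infty$ with $L^{-1}\log\ell_0^2\to s$. Then, for large $T$, there is an admissible $\psi$ such that
\[
\inf_{\ell\ge\ell_0}\mathcal W_\ell(\psi)\ge(1-\dl)\,nF(a(s)),\qquad\sup\log\psi^2\le C_0n,\qquad\int|x|^2\psi^2d\g\le C_0n,
\]
where $C_0$ is independent of $T$.
\end{lemma}

\begin{proof}
Note that $n=O(L)$. We first choose the profile $v$. If $a_\infty=0$, let $v=1$. Otherwise, choose a smooth positive $v$ on $\R^2$, constant outside a compact set, such that $\|vu_0\|_{L^2}=1$ and
\begin{align}\label{T1}
\frac{a_\infty}2\int v^4u_0^4\,dx-\frac12\int|\nb v|^2u_0^2\,dx\ge\Big(1-\frac\dl2\Big)F(a_\infty).
\end{align}
To find such a $v$, take a non-negative almost optimizer for \eqref{F} in $C_c^\infty$, add a small multiple of $u_0$, and normalize. Put $\rho=v^2u_0^2$, $\nu=\rho^{\otimes n}dx$, and $\Phi=v^{\otimes n}$. The constants below may depend on $v$.

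Next, let $\theta=\bb^2s/(1-\bb^2s)$ and $R=L^{-10}$. Let $r=C/\ell_0$, with $C$ so large that $V_\ell$ is supported in $\{|x|\le r\}$ for all $\ell\ge\ell_0$. If $s=0$, put $\chi=0$. If $s>0$, then $r\ll R$. In this case, take the continuous radial function which equals $\theta$ for $|x|\le2r$, vanishes for $|x|\ge R/2$, and is harmonic in between. Let $\chi$ be its radial mollification at scale $r$. Then
\[
\|\nb\chi\|_{L^2}^2\le\frac{2\pi\theta^2}{\log(R/4r)}=(1+o(1))\frac{\ld\theta^2}{\bb^2s}.
\]
In both cases, $0\le\chi\le\theta$, $\chi=\theta$ for $|x|\le r$, $\chi=0$ for $|x|\ge R$, $\|\nb\chi\|_{L^1}\les R$, and
\begin{align}\label{T2}
\ld(1+\theta)^2-\|\nb\chi\|_{L^2}^2\ge\frac{\ld}{1-\bb^2s}-o(\ld).
\end{align}
We define
\[
G=1+\sum_{i<j}\chi(x_i-x_j),\qquad\psi=\Phi G/\|\Phi G\|_{L^2(\g)}.
\]
This function is admissible. We have $1\le G\les n^2$ and $\nu(G\ne1)\les n^2R^2$. Hence
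\[
1\le\|\Phi G\|_{L^2(\g)}^2=\int G^2d\nu\le1+Cn^6R^2=1+o(1).
\]
It follows that $\log\psi^2\le Cn$. By the Cauchy--Schwarz inequality, $\int|x|^2G^2d\nu\les n+n^6R\les n$.

It remains to estimate $\mathcal W_\ell(\Phi G)$. Under $\nu$, the density of $x_1-x_2$ is continuous and equals $\|\rho\|_{L^2}^2$ at the origin. Since $G\ge1+\theta$ on the support of $V_\ell(x_i-x_j)$,
\[
\int W_\ell G^2d\nu\ge(1-o(1))\binom n2\ld(1+\theta)^2\|\rho\|_{L^2}^2,
\]
uniformly in $\ell\ge\ell_0$. For the gradient term, write $\nb(\Phi G)=\Phi\,(G\nb\log\Phi+\nb G)$. Using $|\nb\log\Phi|^2\les n$ and the boundedness of $\rho$, we have
\begin{align*}
\frac12\int G^2|\nb\log\Phi|^2d\nu&=\frac n2\int|\nb v|^2u_0^2\,dx+O(n^7R^2),\\
\int G\,|\nb\log\Phi|\,|\nb G|\,d\nu&\les n^5R,\\
\frac12\int|\nb G|^2d\nu&=(1+o(1))\binom n2\|\nb\chi\|_{L^2}^2\|\rho\|_{L^2}^2+O(n^3R^2).
\end{align*}
The last error accounts for the products $\nb\chi(x_i-x_j)\cdot\nb\chi(x_i-x_k)$ with $j\ne k$. The three terms involving $R$ are $O(L^{-5})$, which is $o(n^2\ld)$. By \eqref{T2},
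\[
\mathcal W_\ell(\Phi G)\ge n\bigg\{(1-o(1))\frac{a(s)}2\|\rho\|_{L^2}^2-\frac12\int|\nb v|^2u_0^2\,dx\bigg\}.
\]
If $a_\infty>0$, we conclude by \eqref{T1}. If $a_\infty=0$, the right-hand side equals $(1-o(1))\,na(s)/(8\pi)$, and we conclude by Lemma \ref{LEM:F}\,(i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:mom}]
Passing to subsequences, we may assume that $n/L$ converges. Since $F(a(s))\ges n/L$, the right-hand side of \eqref{mom1} is $\ges n^2$. Errors of size $o(n^2)$ are therefore negligible. By \eqref{mom} and \eqref{neg}, it suffices to estimate the quantity $\mathcal M$ of Lemma \ref{LEM:var}.

We have $\ell(\tau_T)^2=T(1-e^{-S})/S$, read as $T$ when $S=0$, and $\tau_T=S+\log\ell(\tau_T)^2$. Hence
\begin{align}\label{M1}
\log\ell(\tau_T)^2=(1-\al)L+o(L),\qquad\tau_T=S+(1-\al)L+o(L).
\end{align}

\smallskip\noindent
$\bullet$ {\bf Upper bound.}
For $0\le\tau\le\tau_T$, let $s_\tau=\min(\tau/L,1-\al)$ and $a_\tau=(1+\dl)a(s_\tau)$. By \eqref{aend}, $a_\tau\le a_*$ if $\dl>0$ is small and $T$ is large. The function $\ell(\tau)$ is increasing and at most $e^{\tau/2}$. Thus \eqref{M1} gives $2\log_+\ell(\tau)\le(s_\tau+o(1))L$, and
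\[
\ld\Big(\frac{\log_+\ell(\tau)}{2\pi}+\frac n{a_\tau}\Big)\le\bb^2s_\tau+\frac{1-\bb^2s_\tau}{1+\dl}+o(1)\le1-\frac{\dl(1-\bb^2)}{1+\dl}+o(1),
\]
uniformly in $\tau$. By Proposition \ref{PROP:key} in the harmonic case and \eqref{GST}, Lemma \ref{LEM:var}\,(i) applies for large $T$ with
\[
\Theta(\tau)=nF(a_\tau)+\eta_na_\tau n\le(1+8\pi\eta_n)\,nF(a_\tau).
\]
Moreover, by \eqref{M1},
\[
\int_0^{\tau_T}F(a(s_\tau))d\tau=L\int_0^{1-\al}F(a(s))ds+(S+o(L))\,F(a(1-\al)).
\]
Letting $T\to\infty$ and then $\dl\to0$, and using \eqref{Fcont}, we obtain the upper bound in \eqref{mom1}.

\smallskip\noindent
$\bullet$ {\bf Lower bound.}
Fix an integer $m\ge1$ and let $s_k=k(1-\al)/m$. We use the intervals
\begin{align*}
J_k&=[s_kL+\sqrt L,\ s_{k+1}L],\quad0\le k<m,&&\text{omitted if }\al=1,\\
J_m&=[s_mL+\sqrt L,\ \tau_T],&&\text{omitted if }S=0.
\end{align*}
By \eqref{M1}, they lie in $[0,\tau_T]$ for large $T$, and $|J_m|=(1+o(1))S$. Let $\ell_k=\ell(s_kL+\sqrt L)$, which is the minimum of $\ell(\tau)$ on $J_k$. Since $\ell(\tau)^{-2}=e^{-\tau}+S/T$, we have $\ell_k\to\infty$ and $L^{-1}\log\ell_k^2\to s_k$.

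Let $\psi_k$ be given by Lemma \ref{LEM:trial} for $s_k$ and $\ell_k$. Lemma \ref{LEM:var}\,(ii) yields
\[
\mathcal M\ge(1-\dl)\,n\sum_k|J_k|F(a(s_k))-O(n),
\]
where the last term is $o(n^2)$ for fixed $m$ and $\dl$. For $s_k\le s\le s_{k+1}$, we have $a(s)/a(s_k)=1+O(1/m)$. We let $T\to\infty$, and then $m\to\infty$ and $\dl\to0$. In view of \eqref{Fcont}, this gives the lower bound in \eqref{mom1}.
\end{proof}

\section{Strong coupling regime: the upper tail and blowup of moments}\label{SEC:strong}

In this section we prove Theorem \ref{THM:1} and Theorem \ref{THM:2}\,(ii). We first bound the moments beyond the threshold. This uses the flat case of Proposition \ref{PROP:key}, at a length scale where the effective coupling is still below $a_*$.

\begin{lemma}\label{LEM:flat}
Let $\al\in[0,1]$, and let $\ell_0\ge1$ satisfy $L^{-1}\log\ell_0^2\to1-\al$. If $n/L\to\kk\in(0,\kk_\al)$, then, for large $T$,
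\[
\log\E[Z^n]\le nL+nT\ell_0^{-2}.
\]
\end{lemma}

\begin{proof}
We have
\[
\ld\Big(\frac{\log\ell_0}{2\pi}+\frac n{a_*}\Big)\to\bb^2(1-\al)+\frac{4\pi\bb^2\kk}{a_*}<1.
\]
Proposition \ref{PROP:key} in the flat case, with $a=a_*$, gives $W_{\ell_0}\le-\frac12\Dl+n$ on symmetric functions for large $T$. By dilation, $W_\ell\le-\frac12\Dl+n\ell^2/\ell_0^2$ for every $\ell>0$. Take $\om=0$, so that $\ell(\tau)^2=e^\tau$ and $\tau_T=L$. By \eqref{GST}, Lemma \ref{LEM:var}\,(i) applies with $\Theta(\tau)=\frac n2+ne^\tau\ell_0^{-2}$. The claim follows from \eqref{mom} and \eqref{neg}, since $\ld n^2=O(n)$.
\end{proof}

Since $\Ld'\le x_c$, tilting by $Z^n$ in the weak coupling regime does not reach heights above $x_cL$. We tilt instead by powers of $Z_\om$ and tune $\om$ to the desired height. Set
\[
\Xi=\log Z_\om-S/2,
\]
so that $\Xi\le\log Z$ by \eqref{comp}. Given $\al\in[0,1]$, define
\[
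g(\kk)=\frac12-F\Big(\frac{a_*\kk}{\kk_\al}\Big),\qquad d(\kk)=-\frac d{d\kk}\big(\kk g(\kk)\big),\qquad0<\kk<\kk_\al.
\]
By Lemma \ref{LEM:F}, $g$ is concave and positive, and it tends to $0$ at $\kk_\al$. Thus $\log g$ is locally Lipschitz and tends to $-\infty$ at $\kk_\al$, so $-g'/g$ is unbounded above near $\kk_\al$. Hence there are points of differentiability $\kk^{(j)}$ of $g$ such that
\begin{align}\label{steep}
\kk^{(j)}\uparrow\kk_\al,\qquad d(\kk^{(j)})>0,\qquad g(\kk^{(j)})/d(\kk^{(j)})\to0.
\end{align}
At these points, the cost of the confinement will be negligible compared with the height that it produces.

\begin{proof}[Proof of Theorem \ref{THM:1}]
Write $\mathcal J=-\log\PP(\log Z\ge y)$. Passing to subsequences, we may assume that $y/L\to x\in[0,\infty]$ and $L^{-1}\log y\to\al\in[0,1]$. By Lemma \ref{LEM:F}\,(iii), it suffices to prove (a), (b), and (c).

\smallskip\noindent
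$\bullet$ {\bf Case 1:} $x=0$.
By Theorem \ref{THM:2}\,(i), $y^{-2}\log\E[Z^{\lfloor ty\rfloor}]\to\s^2t^2/2$ for every $t>0$. Markov's inequality with $t=\s^{-2}$ gives $\liminf\mathcal J/y^2\ge1/(2\s^2)$. Lemma \ref{LEM:GE}, applied to $\log Z$ with $p=m=y$ and $t_0\downarrow\s^{-2}$, gives the matching bound.

\smallskip\noindent
$\bullet$ {\bf Case 2:} $0<x<\infty$.
Here $\al=0$. By Theorem \ref{THM:2}\,(i), $L^{-2}\log\E[Z^{\lfloor\kk L\rfloor}]\to\Ld(\kk)$ for $0<\kk<\kk_c$. Markov's inequality and the continuity of $\Ld$ give $\liminf\mathcal J/L^2\ge I(x)$.

Suppose first that $x<x_c$. Given $x'\in(x,x_c)$, choose $t_0\in(0,\kk_c)$ with $\Ld'(t_0)=x'$. Lemma \ref{LEM:GE} with $p=m=L$ gives $\limsup\mathcal J/L^2\le I(x')$. We then let $x'\downarrow x$.

Suppose now that $x\ge x_c$. Given $x'>x$ and $t_0=\kk^{(j)}$, choose $\om$ so that
\[
S=bL,\qquad b=\frac{x'-\Ld'(t_0)}{d(t_0)}>0.
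\]
By Proposition \ref{PROP:mom} and \eqref{aend},
\[
L^{-2}\log\E\big[e^{\lfloor\kk L\rfloor\Xi}\big]\to\Gamma(\kk):=\Ld(\kk)-b\kk g(\kk),\qquad0<\kk<\kk_c.
\]
Our choice of $b$ gives $\Gamma'(t_0)=x'$. By \eqref{comp} and Lemma \ref{LEM:GE},
\[
\limsup\frac{\mathcal J}{L^2}\le t_0x'-\Gamma(t_0)\le t_0x'-\Ld(t_0)+t_0x'\frac{g(t_0)}{d(t_0)}.
\]
Let $j\to\infty$ and then $x'\downarrow x$. By \eqref{steep}, the right-hand side tends to $\kk_cx-\Ld(\kk_c)=I(x)$.

\smallskip\noindent
$\bullet$ {\bf Case 3:} $x=\infty$.
We have to show that $\mathcal J/(Ly)\to\kk_\al$. Let $0<\kk<\kk_\al$ and $n=\lfloor\kk L\rfloor$. Lemma \ref{LEM:flat} with $\ell_0^2=TL/y$ gives
\[
\log\E[Z^n]\le nL+ny/L=o(ny).
\]
By Markov's inequality, $\liminf\mathcal J/(Ly)\ge\kk$. We then let $\kk\uparrow\kk_\al$.

For the converse, given $x'>1$ and $t_0=\kk^{(j)}$, choose $\om$ so that $S=by$ with $b=x'/d(t_0)$. Then $L\ll S=o(T)$ and $L^{-1}\log(1+S)\to\al$. By Proposition \ref{PROP:mom} and \eqref{aend},
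\[
(Ly)^{-1}\log\E\big[e^{\lfloor\kk L\rfloor\Xi}\big]\to\Gamma(\kk):=-b\kk g(\kk),\qquad0<\kk<\kk_\al,
\]
and $\Gamma'(t_0)=x'$. By \eqref{comp} and Lemma \ref{LEM:GE} with $p=L$ and $m=y$,
\[
\limsup\frac{\mathcal J}{Ly}\le t_0x'\Big(1+\frac{g(t_0)}{d(t_0)}\Big).
\]
Letting $j\to\infty$ and then $x'\downarrow1$, we obtain $\limsup\mathcal J/(Ly)\le\kk_\al$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}\,(ii)]
Let $0<\al<\al_*$, so that $\kk_\al<\kk$. By Theorem \ref{THM:1} with $y=T^\al$,
\[
\log\E[Z^n]\ge ny+\log\PP(\log Z\ge y)=(\kk-\kk_\al+o(1))\,LT^\al.
\]
This proves the lower bound.

If $\al_*<1$, take $\al\in(\al_*,1)$, so that $\kk<\kk_\al$. Lemma \ref{LEM:flat} with $\ell_0^2=T^{1-\al}$ gives $\log\E[Z^n]\les LT^\al$, and we let $\al\downarrow\al_*$. If $\al_*=1$, then \eqref{mom} and $V\le V(0)$ give $\log\E[Z^n]\le\ld n^2V(0)T\les LT$.
\end{proof}

\end{document}
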